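\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\emb}{\mathrm{emb}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\p}{\boldsymbol{p}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\hY}{\widehat Y}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Normal and log-normal approximation\\ for large subgraph count in random hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
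The number of copies of a hypergraph $H$ in a non-uniform and inhomogeneous random hypergraph is studied when $H$ depends on $n$ and may be spanning. For \emph{every} sequence of hypergraphs with bounded degrees and edge sizes, we prove that the logarithm of the count is asymptotically normal once the edge probabilities, kept away from one, exceed the expectation threshold by a polylogarithmic factor. In the same range the count is given, up to a factor $1+o(1)$, by an explicit function of small subgraph counts. We also determine when the count itself is asymptotically normal. The results are new already for $\mathbb G(n,p)$. They rest on a zero-free region for the generating polynomial of the Hoeffding decomposition.
\end{abstract}

\noindent{\small 2020 MS Classification: 05C65, 05C80, 60F05.\\
\emph{Key words and phrases}: random hypergraph, spanning subgraph, asymptotic normality, log-normal distribution, expectation threshold, cluster expansion.}

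\section{Introduction}

In the random hypergraph $\mathbb H(n,\p)$, $\p=(p_1,\dots,p_n)$, each non-empty set $e\subseteq[n]$ is an edge with probability $p_{|e|}$, independently of the other sets. The edges of size two form the binomial random graph $\mathbb G(n,p)$. We write $Z_H^n$ for the number of copies of a hypergraph $H$ in $\mathbb H(n,\p)$, and $\widetilde Z_H^n$ for its standardization.

For fixed $H$ the fluctuations of $Z_H^n$ are well understood. Ruci\'nski \cite{Ruc} proved that in $\mathbb G(n,p)$, with $p$ bounded away from one, $\widetilde Z_H^n$ converges to a standard normal variable $\mathcal N$ exactly when
\begin{equation}\label{eq:ruc}
\min_{F\subseteq H:\,e_F\ge1}\E[Z_F^n]\to\infty .
\end{equation}
Rates of convergence were found in \cite{BKR,PS}, and uniform hypergraphs were treated in \cite{dJ}. Michalczuk, Nieradko and Serafin \cite{MNS}, whose paper is our starting point, obtained the criterion and rates for $\mathbb H(n,\p)$. In short, a small subgraph count is normal as soon as the subgraph appears.

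When $H$ grows with $n$, there is a general theory of appearance. The threshold for a hypergraph of bounded degree lies within a logarithmic factor of the expectation threshold of Kahn and Kalai \cite{KK}, as follows from \cite{FKNP}; see also \cite{KMP}. Limit laws for the count, on the other hand, concern particular families. Janson \cite{Jan} proved that the numbers of perfect matchings, Hamilton cycles and spanning trees in $\mathbb G(n,p)$ are asymptotically log-normal down to $p$ of order about $n^{-1/2}$. Gao \cite{Gao} added further families, among them triangle factors in dense random graphs. Gao and Sato \cite{GS} located the passage from the normal to the log-normal law for matchings of growing size, and Chin \cite{Chin} treated non-linear Hamilton cycles in hypergraphs. In all these works the count is of the order of its mean, at least after conditioning on the number of edges. Outside that regime, the methods of \cite{JKV,GK} determine $\log Z_H^n$ for certain factors and for Hamilton cycles up to errors $O(n)$ and $o(n)$, respectively.

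This article gives a counterpart of Ruci\'nski's theorem that assumes nothing about the size or the shape of $H$. For any sequence of hypergraphs of bounded degree, $\log Z_H^n$ is asymptotically normal as soon as the edge probabilities exceed the expectation threshold by a factor of order $\log^7n$. Growing degrees are allowed at the price of a power of the maximum degree, and some such price is unavoidable. In the same range we determine $Z_H^n$ up to a factor $1+o(1)$, although it may be smaller than its mean by a factor $\exp(n^{1-o(1)})$.

As in \cite{Jan,MNS}, we begin with the Hoeffding decomposition. For large $H$ its terms cancel almost completely, so their variances say little about the sum. We therefore regard them as coefficients of a random polynomial and show that it has no zeros in a large disc. Its logarithm can then be truncated, as in Barvinok's interpolation method \cite{Bar}. Zero-free regions due to random cancellation are known for permanents of dense random matrices \cite{EM,KL}. Our argument is of a different kind. It bounds the Kirkwood--Salsburg equations of a polymer model \cite{GrK} relative to the norm of their own solution, so that no moment of $Z_H^n$ is needed.

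Section 2 introduces the parameters and the decomposition, and Section 3 states the results. The zero-free region is established in Section 4 and the limit theorems in Section 5. A general self-normalized inequality, used in Section 4, is proved in the Appendix.

\section{Preliminaries}

\subsection{Basic properties of the model}

An integer $k\ge1$ and a number $\bar p\in(0,1)$ are fixed throughout. The hypergraph $H=H_n$ has at least one edge, at most $n$ vertices, edges of size at most $k$, and maximum degree $\Delta=\Delta_n$. We assume that $0<p_{|e|}\le\bar p$ for $e\in E(H)$, and that $n$ is large. Isolated vertices multiply $Z_H^n$ by a deterministic factor, so we exclude them and identify every hypergraph with its edge set. By $K_n^*$ we denote the complete hypergraph on $[n]$, restricted to the edge sizes present in $H$. It has at most $n^k$ edges.

For a hypergraph $F$ with $v_F$ vertices and $e_F$ edges, let $\emb(F,H)$ be the number of injections $V(F)\to V(H)$ that map edges to edges. Put
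\[
P_F=\prod_{e\in E(F)}p_{|e|},\qquad Q_F=\prod_{e\in E(F)}(1-p_{|e|}),\qquad
a_F=\frac{\emb(F,H)}{n^{v_F}},\qquad \theta_F=a_F\frac{Q_F}{P_F}.
\]
Both $a_F$ and $\theta_F$ are at most the product of their values on the components of $F$. Our results are expressed through
\begin{equation}\label{eq:param}
\kappa=\min_{\substack{F\subseteq H\\ e_F\ge1}}\big(\E[Z_F^n]\big)^{1/e_F},\qquad
\kappa_1=\min_{\substack{F\subseteq H\\ \text{connected}}}\big(n^{v_F-1}P_F\big)^{1/e_F},\qquad
\sigma^2=\sum_{\substack{F\subseteq H\\ \text{connected}}}\theta_F .
\end{equation}
A connected hypergraph always has an edge, and sums over $F\subseteq H$ run over subhypergraphs, not over isomorphism types. Note that $\kappa$ is the factor by which $\p$ exceeds the expectation threshold.

The letter $C$ stands for a quantity $(2\Delta)^{c}$, where $c\ge1$ depends only on $k,\bar p$ and may change from line to line. We use two standard facts. A given vertex of $H$ lies in at most $(\ee k\Delta)^j\le C^j$ connected subhypergraphs with $j$ edges. A connected hypergraph with $j$ edges has at most $(k!\Delta)^j\le C^j$ embeddings into $H$ with a prescribed image of one vertex.

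Let $(n)_v=n!/(n-v)!$ and $\pi_v=n^v/(n)_v$, so that $1\le\pi_v\le\ee^v$. If $F\subseteq H$ has $m$ components, then it has at most $\emb(F,H)\le n^mC^{e_F}$ automorphisms, while $n^{v_F}P_F\ge n^m\kappa_1^{e_F}$. Hence
\begin{equation}\label{eq:kk1}
\kappa\ge\kappa_1/C .
\end{equation}

Let $\Sigma$ be the disjoint union of $V(H)$ and $[n]$. A \emph{configuration} is a pair $\omega=(F,\phi)$, where $F\subseteq H$ may be empty and $\phi:V(F)\to[n]$ is injective. It has $v_\omega=v_F$ vertices, \emph{image} $J_\omega=\phi(F)\subseteq K_n^*$ and \emph{support} $S_\omega=V(F)\cup V(J_\omega)\subseteq\Sigma$. We call $\omega$ a \emph{polymer} if $F$ is connected. Thus a configuration is the same as a set of polymers with disjoint supports. Let $\cP_j$ be the set of polymers with $j$ edges, and let $\cP_j(z)=\{\omega\in\cP_j:z\in S_\omega\}$.

For $J\subseteq K_n^*$ we have $a_J=\sum_{\omega:J_\omega=J}n^{-v_\omega}$. Consequently
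\begin{equation}\label{eq:JF}
\sum_{J\subseteq K_n^*:\,v_J=v}a_J^2\frac{Q_J}{P_J}=\frac1{\pi_v}\sum_{F\subseteq H:\,v_F=v}\theta_F ,
\end{equation}
and the same holds with both sums restricted to connected hypergraphs.

\begin{lemma}\label{lem:count}
Assume $\kappa\ge1$. Let $z\in\Sigma$, $x\ge1$ and $I,L\subseteq K_n^*$ with $e_I\ge1$. Then
\begin{itemize}
\item[(a)] $\sum_{\omega\in\cP_j(z)}n^{-v_\omega}\le C^j$ and $\sum_{\omega\in\cP_j:\,J_\omega\supseteq I}n^{-v_\omega}\le C^ja_I$;
\item[(b)] $a_I/P_I\le(C/\kappa)^{e_I}$;
\item[(c)] $a_I/P_I\le\sigma\,C^{e_I}\kappa^{-e_I/2}$;
\item[(d)] $\sum_{\omega\in\cP_j(z)}n^{-v_\omega}x^{e_{J_\omega\cap L}}/P_{J_\omega\cap L}\le C^j(1+x/\kappa)^{e_L}$;
\item[(e)] $\sum n^{-v_\omega-v_{\omega'}}/P_{J_\omega\cap J_{\omega'}}\le C^{i+j}\sigma^2$, where the sum is over $\omega\in\cP_i$, $\omega'\in\cP_j$ whose images share an edge.
\end{itemize}
\end{lemma}

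\begin{proof}
(a) If $z\in V(H)$, there are at most $C^j$ choices of $F$ and $n^{v_F}$ choices of $\phi$. If $z\in[n]$, these numbers are $nC^j$ and $v_Fn^{v_F-1}$. For the second bound, choose the embedding $\phi^{-1}$ of $I$, then $F$, and then the images of the remaining $v_F-v_I$ vertices.

(b) We may assume that $I$ is connected and $a_I>0$. Let $F$ be the union of a maximal family of vertex-disjoint copies of $I$ in $H$, say $m$ of them. The image of every embedding of $I$ meets $V(F)$, so $\emb(I,H)\le mC^{e_I}$. On the other hand,
\[
\kappa^{me_I}\le\E[Z_F^n]\le\frac{(n^{v_I}P_I)^m}{m!}\le\Big(\frac{\ee\,n^{v_I}P_I}{m}\Big)^m ,
\]
which gives $m\le\ee\,n^{v_I}P_I\kappa^{-e_I}$.

(c) If $a_I>0$, a component $I_0$ of $I$ satisfies $a_{I_0}/P_{I_0}=\theta_{I_0}/Q_{I_0}\le C^{e_{I_0}}\sigma^2$. Applying (b) to the other components, we get $a_I/P_I\le C^{e_I}\sigma^2$. Now take the geometric mean with (b).

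(d) Split the sum according to $I=J_\omega\cap L$. By (a) and (b), each $I$, empty or not, contributes at most $C^j(x/\kappa)^{e_I}$.

(e) By (a), the sum over $\omega'$ is at most $C^j\sum_{\emptyset\ne I\subseteq J_\omega}a_I/P_I$. By (b), we may keep only connected $I$ at the cost of a factor $C^i$. Summing over $\omega$ with (a), we obtain at most $C^{i+j}\sum a_I^2/P_I$, taken over connected $I$ with $e_I\le i$. It remains to use $Q_I\ge C^{-i}$ and \eqref{eq:JF}.
\end{proof}

By (b), the connected $F\subseteq H$ with $j$ edges contribute at most $n(C/\kappa)^j$ to $\sigma^2$. So if $\kappa$ exceeds a large enough power of $2\Delta$, then
\begin{equation}\label{eq:tail}
\sum_{F\text{ connected}}\ee^{8v_F}\theta_F\le\frac{Cn}{\kappa},\qquad\quad
\sum_{F\text{ connected}:\,v_F=v}\theta_F\le n\kappa^{-v/(2k)} .
\end{equation}
A single edge shows that $\sigma^2\ge(1-\bar p)n^{-k}$.

\subsection{Hoeffding decomposition}

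Let $X_e$ be the indicator that $e$ is present, and let $Y_e=X_e/p_{|e|}-1$. The products $Y^J=\prod_{e\in J}Y_e$ are orthogonal, with $\E[(Y^J)^2]=Q_J/P_J$. The ratio $W=Z_H^n/\E[Z_H^n]$ is the average of $\prod_{e\in E(H)}(1+Y_{\phi(e)})$ over all injections $\phi:V(H)\to[n]$. Expanding the product and using \eqref{eq:JF}, we get
\begin{equation}\label{eq:hoeff}
W=\sum_{J\subseteq K_n^*}\pi_{v_J}a_JY^J,\qquad \Var[W]=\sum_{F\subseteq H:\,e_F\ge1}\pi_{v_F}\theta_F\ge\sigma^2 .
\end{equation}
Our main object is the random polynomial
\begin{equation}\label{eq:Xi}
\Xi(t)=\sum_{J\subseteq K_n^*}t^{v_J}a_JY^J=\sum_{\omega}w(\omega),\qquad w(\omega)=(t/n)^{v_\omega}Y^{J_\omega},
\end{equation}
where $\omega$ runs over all configurations. It has degree at most $n$, and $\Xi(0)=1$. Let $\nu$ be the law of $n/\Gamma$, where $\Gamma$ has density $x^n\ee^{-x}/n!$ on $(0,\infty)$. The $v$-th moment of $\nu$ is $\pi_v$ for $v\le n$, and therefore
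\begin{equation}\label{eq:gamma}
W=\int_0^\infty\Xi(t)\,\nu(dt).
\end{equation}
Integral formulas of this type are classical for matchings \cite{God}; see \cite{Li} for a recent use together with a cluster expansion.

Define $\psi_v$ by the formal expansion $\log\Xi(t)=\sum_{v\ge1}\psi_vt^v$. The coefficient of $t^v$ in $\Xi$ is an affine combination of the counts $Z_F^n$ with $F\subseteq H$ and $v_F\le v$. Hence $\psi_v$ is a polynomial in these counts, with deterministic coefficients.

Mixed moments will be bounded by means of $\hY_e=1+X_e/p_{|e|}\ge|Y_e|$. For a sequence $J_1,\dots,J_m\subseteq K_n^*$ put $J_i'=J_i\cap(J_1\cup\dots\cup J_{i-1})$. Since $\hY_e\le2/p_{|e|}$ and $\E[\hY_e]=2$,
\begin{equation}\label{eq:mom}
\E\Big[\prod_{i=1}^m\hY^{J_i}\Big]\le\prod_{i=1}^m\frac{2^{e_{J_i}}}{P_{J_i'}} .
\end{equation}
The right-hand side does not depend on the order of the sequence. It also bounds the product of the corresponding moments over the blocks of any partition of $[m]$. If exactly $u$ edges belong to only one $J_i$, then
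\begin{equation}\label{eq:single}
u\ge\sum_ie_{J_i}-2\sum_ie_{J_i'} .
\end{equation}

\subsection{Notation}
\begin{itemize}
\item $A$ is a sufficiently large constant depending only on $k$ and $\bar p$. It may differ between statements, and it is chosen after all the exponents hidden in $C$.
\item For polymers $\omega_1,\omega_2,\dots$ we abbreviate $J_i=J_{\omega_i}$, $S_i=S_{\omega_i}$ and $v_i=v_{\omega_i}$.
\item A sequence of polymers is a \emph{double cover} if no edge belongs to exactly one $J_i$.
\item $o_P(b_n)$ is a random variable whose ratio to $b_n$ tends to zero in probability.
\end{itemize}

\section{Main results}

\subsection{General case}

If $\kappa\le1$, Markov's inequality gives $\P(Z_H^n>0)\le\kappa$. Thus there is nothing to count when $\kappa\to0$. The first theorem identifies the limit law when $\kappa$ is only slightly large.

\begin{theorem}\label{thm:clt}
Let $H=H_n$ be any sequence of hypergraphs as in Section 2. Assume that
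\begin{equation}\label{eq:cond}
\kappa\ge(2\Delta)^A\log^7n\qquad\text{or}\qquad\kappa_1\ge(2\Delta)^A\log n .
\end{equation}
Then $\P(Z_H^n>0)\to1$, and a median $M_n$ of $\log Z_H^n$ satisfies
\[
\frac{\log Z_H^n-M_n}{\sigma}\overset d\longrightarrow\mathcal N,\qquad
M_n=\log\E[Z_H^n]-\frac{\sigma^2}2+o(\sigma+\sigma^2).
\]
\end{theorem}

In particular, if $\sigma\to s\in(0,\infty)$, then $Z_H^n/\E[Z_H^n]$ converges in distribution to $\exp(s\mathcal N-s^2/2)$. The main content of the theorem is the case $\sigma\to\infty$, in which $\sigma^2$ may be as large as $n^{1-o(1)}$. No logarithmic factor is needed for the normal regime.

\begin{theorem}\label{thm:normal}
Assume that $\kappa\ge(2\Delta)^A$ and $\kappa\to\infty$. Then $\widetilde Z_H^n\overset d\to\mathcal N$ if and only if $\sigma\to0$.
\end{theorem}

For fixed $H$, both $\kappa\to\infty$ and $\sigma\to0$ are equivalent to \eqref{eq:ruc}. The necessity of $\sigma\to0$ holds without any assumption on $\kappa$, by the short argument of \cite{MNS}. Indeed, $Z_H^n\ge0$ and \eqref{eq:hoeff} give $\widetilde Z_H^n\ge-1/\sigma$, whereas $\mathcal N$ is unbounded from below.

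Theorem \ref{thm:clt} is deduced from the following asymptotic formula for the count.

\begin{theorem}\label{thm:formula}
Let $\rho=\rho_n\ge100$, and assume that
\begin{equation}\label{eq:condrho}
\kappa\ge(\rho\Delta)^A\log^7n\qquad\text{or}\qquad\kappa_1\ge(\rho\Delta)^A\log n .
\end{equation}
Then, with probability at least $1-1/n$, the polynomial $\Xi$ has no zero in the disc $|t|\le\rho$, we have $Z_H^n>0$, and for every integer $\ell\ge1$
\[
\bigg|\log\frac{Z_H^n}{\E[Z_H^n]}-\log\int_0^2\exp\Big(\sum_{v\le\ell}\psi_vt^v\Big)\nu(dt)\bigg|\le n\Big(\frac2\rho\Big)^{\ell}+2\ee^{-n/10}.
\]
\end{theorem}

\subsection{Homogeneous case}

Let $\p=(p,\dots,p)$, and let $p_c(H)$ be the value of $p$ at which $\P(Z_H^n>0)=1/2$. The parameter $\kappa$ is proportional to $p$ and is at least $1/2$ at $p_c(H)$. So $\kappa\ge p/(2p_c(H))$, and we obtain the following.

\begin{cor}
Let $\Delta$ be bounded. There is a constant $K$ such that, whenever
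\[
Kp_c(H)\log^7n\le p\le\bar p ,
\]
the variable $\log Z_H^n$ is asymptotically normal. In this range, with probability at least $1-1/n$, the counts of subhypergraphs on $O(\log n)$ vertices determine $Z_H^n$ up to a factor $1+O(1/n)$. If $p\ge n^{\varepsilon}p_c(H)$ for a fixed $\varepsilon>0$, then subhypergraphs on $O(1/\varepsilon)$ vertices suffice.
\end{cor}

For the last assertion, take $\rho=n^{\varepsilon/(2A)}$ in Theorem \ref{thm:formula}.

\begin{example}
Every connected graph $F$ of maximum degree at most $\Delta$ satisfies $e_F/(v_F-1)\le(\Delta+1)/2$. So, for bounded $\Delta$, the second condition in \eqref{eq:cond} covers \emph{all} graphs $H$ on at most $n$ vertices when $p\ge Kn^{-2/(\Delta+1)}\log n$. It covers the square of a Hamilton cycle and the spanning square grid when $p\ge Kn^{-1/2}\log n$. For any given spanning tree of bounded degree it applies when $p\ge K\log n/n$, and then $\sigma^2\sim2(1-p)/p$.
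\end{example}

\begin{example}
Let $H$ consist of $m\le n/v_G$ disjoint copies of a fixed connected hypergraph $G$, and let $\Phi$ be the minimum of $n^{v_F}p^{e_F}$ over connected $F\subseteq G$. Then $\sigma^2$ is of order $m^2/\Phi$. For $m\le\Phi$, the proof of \eqref{eq:kk1}, with $O(m)$ embeddings per component, gives $\kappa\ge c_G(\Phi/m)^{1/e_G}$. Hence $Z_H^n$ is asymptotically normal exactly when $m=o(\sqrt\Phi)$. Its logarithm remains so up to $m=c_G'\Phi/\log^{7e_G}n$, while $\P(Z_H^n>0)\to0$ when $m/\Phi\to\infty$. The case $G=K_2$ is the transition studied in \cite{GS}.
\end{example}

\begin{remark}
A power of $\Delta$ is needed in \eqref{eq:cond}. Let $H$ be a star with $\Delta=\lfloor n^{0.9}\rfloor$ edges and let $p=1/2$, so that $\kappa\ge(n-1)/(2\Delta)$. Then $\log Z_H^n=\log\binom D\Delta+O(\log n)$, where $D$ is the maximum degree of $\mathbb G(n,1/2)$. The variable $D$ has Gumbel fluctuations of order $\sqrt{n/\log n}$ \cite{Bol}, and a unit increment of $D$ changes $\log\binom D\Delta$ by $(2+o(1))\Delta/n$. So the limit law of $\log Z_H^n$ is Gumbel as well.

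One logarithm is also needed, since a perfect matching requires the absence of isolated vertices. We do not expect the exponent $7$ to be optimal. Rates of convergence and probabilities tending to one, both treated in \cite{MNS} for fixed $H$, are not addressed here.
\end{remark}

\section{Zero-free region}

Throughout this section we assume \eqref{eq:condrho}. By \eqref{eq:kk1}, $\kappa\ge(\rho\Delta)^{A/2}\log n$. Since $\kappa\le n^kp_{|e|}$ for $e\in E(H)$, we also have $\rho\Delta\le n$ and $n^{-k}\le p_{|e|}\le1-n^{-k}$.

Fix a complex $t$ with $|t|\le\rho$, and let $q$ be the smallest even integer with $q\ge\log n$. For complex vectors $\y$ indexed by the subsets of $\Sigma$, and for $S\subseteq\Sigma$, define
\[
\|\y\|^q=\sum_{U\subseteq\Sigma}8^{-q|U|}|\y(U)|^q,\qquad (D_S\y)(U)=\mathbf 1_{\{U\cap S=\emptyset\}}\,\y(U\cup S).
\]
Clearly $\|D_S\y\|\le8^{|S|}\|\y\|$. We study the random vectors
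\[
\x(U)=\sum_{\omega:\,S_\omega\cap U=\emptyset}w(\omega),\qquad
\x_{z,j}=\sum_{\omega\in\cP_j(z)}w(\omega)D_{S_\omega}\x ,
\]
where the first sum is over configurations. We have $\x(\emptyset)=\Xi(t)$ and $\x(\Sigma)=1$, so $\|\x\|>0$ always. Separating the polymer whose support contains $z$ gives
\begin{equation}\label{eq:KS}
\x(U)=\x(U\cup\{z\})+\sum_{j\ge1}\x_{z,j}(U),\qquad z\notin U .
\end{equation}
Our aim is the bound $\|\x_{z,j}\|\le2^{-j}\|\x\|$. It will force the coordinate $U=\emptyset$ to carry a large part of the norm. The key observation is that $D_{S_\omega}\x$ depends on no edge meeting $V(J_\omega)$, which makes Proposition \ref{prop:self} applicable.

\begin{lemma}\label{lem:upper}
With probability at least $1-\ee^{-8\lfloor\kappa\rfloor}$,
\begin{equation}\label{eq:upper}
N_{z,j}:=\sum_{\omega\in\cP_j(z)}n^{-v_\omega}\hY^{J_\omega}\le C^j\qquad\text{for all }z\in\Sigma,\ j\ge1 .
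\end{equation}
\end{lemma}

\begin{proof}
Let $r=\lfloor\kappa\rfloor$. Expand $N_{z,j}^r$, apply \eqref{eq:mom}, and sum over $\omega_r,\dots,\omega_1$ in turn, using Lemma \ref{lem:count}(d) with $x=1$ and $e_L\le rj$. This gives $\E[N_{z,j}^r]\le C^{jr}$. Hence $N_{z,j}>(\ee^{10}C)^j$ has probability at most $\ee^{-10rj}$. Since $r\ge\log n$, a union bound completes the proof.
\end{proof}

\begin{lemma}\label{lem:rooted}
With probability at least $1-n^{-7}$, for all $j\ge1$,
\[
\frac{\|\x_{z,j}\|^2}{\|\x\|^2}\le(C\rho^{2k}q)^j\cdot
\begin{cases}\kappa^{-j},& z\in[n],\\ \min\{n\kappa^{-j},\kappa_1^{-j}\},& z\in V(H).\end{cases}
\]
\end{lemma}

\begin{proof}
Let $z\in[n]$. Grouping polymers by their images, write $\x_{z,j}=\sum_Jc_JY^J$, where
\[
c_J=\sum_{\omega:J_\omega=J}(t/n)^{v_\omega}D_{S_\omega}\x,\qquad\|c_J\|\le(C\rho^k)^ja_J\|\x\| .
\]
Apply Proposition \ref{prop:self} with $T=\{z\}$ and $r=q$. By Lemma \ref{lem:count}(b) and \eqref{eq:upper},
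\[
\sum_Ja_J^2\hY^J/P_J\le(C/\kappa)^jN_{z,j}\le(C/\kappa)^j ,
\]
and the first bound follows.

Let $z\in V(H)$. Split $\x_{z,j}$ into $n$ parts according to $y=\phi(z)$, and treat each part in the same way with $T=\{y\}$. The role of $a_J$ is now played by the sum $b_{J,y}$ of $n^{-v_\omega}$ over the polymers with image $J$ and $\phi(z)=y$. We have $b_{J,y}\le C^jn^{-v_J}$. If $b_{J,y}>0$, then $n^{v_J}P_J\ge\max\{\kappa^j,n\kappa_1^j\}$ by \eqref{eq:param}. Therefore
\[
\sum_y\sum_Jb_{J,y}^2\hY^J/P_J\le\frac{C^jN_{z,j}}{\max\{\kappa^j,n\kappa_1^j\}} .
\]
The Cauchy--Schwarz inequality over $y$ costs a factor $n$ and yields the second bound. For each $j$ we have used Proposition \ref{prop:self} at most $2n^2$ times, each time with failure probability at most $n^{-10j}$.
\end{proof}

Under the second condition in \eqref{eq:condrho}, Lemma \ref{lem:rooted} is all we need. Under the first, the factor $n$ is too costly for $j\le q$: a piece of $H$ may have far fewer than $n$ copies in $\mathbb H(n,\p)$, and cancellation between different values of $y$ must be used. The next two lemmas provide it, in the spirit of fluctuation averaging for random matrices \cite{EKY}. In both, $R\ge2$ is a number such that
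\begin{equation}\label{eq:R}
\kappa\ge C_0\rho^{2k}R^2q^7 ,
\end{equation}
where $C_0$ is a large enough quantity of type $C$.

\begin{lemma}\label{lem:insens}
Let $L\subseteq K_n^*$ have at most $q^2$ edges. For complex $s$, let $\x^s$ be obtained from $\x$ by replacing $Y_e$ with $sY_e$ for all $e\in L$. Then, with probability at least $1-\ee^{-7kq^3}$,
\begin{equation}\label{eq:insens}
\|\x^s-\x^0\|\le\frac1{4q}\|\x^0\|\qquad\text{for all }|s|\le R .
\end{equation}
\end{lemma}

\begin{proof}
Put $T=V(L)$ and $\y(U)=\x(U\cup T)$. In each configuration separate the polymers whose images meet $T$. This gives
\[
\x^s=\y+\sum_\omega s^{e_{J_\omega\cap L}}\,w(\omega)D_{S_\omega}\y ,
\]
where $\omega$ runs over the non-empty configurations such that every component of $J_\omega$ meets $T$. On the event \eqref{eq:upper}, the possible images $J$ with $j$ edges satisfy
\[
\sum_Ja_J^2\frac{\hY^J}{P_J}\le\Big(\frac C\kappa\Big)^j\sum_{m\ge1}\ \sum_{j_1+\dots+j_m=j}\ \prod_{i=1}^m\sum_{z\in T}N_{z,j_i}\le\Big(\frac{Cq^2}{\kappa}\Big)^j .
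\]
For each $j$, and each of the $j+1$ values of $e_{J\cap L}$, apply Proposition \ref{prop:self} with $r=kq^3$. The total failure probability, including that of \eqref{eq:upper}, is at most $\ee^{-7r}$. Otherwise, for all $|s|\le R$,
\[
\|\x^s-\y\|\le\sum_{j\ge1}(j+1)\Big(\frac{C\rho^{2k}R^2q^5}{\kappa}\Big)^{j/2}\|\y\|\le\frac{\|\y\|}{10q} .
\]
Using this at $s$ and at $0$, we get \eqref{eq:insens}.
\end{proof}

\begin{lemma}\label{lem:average}
For $z\in\Sigma$ and $j\le q$ we have $\E\big[\|\x_{z,j}\|^q/\|\x\|^q\big]\le(C\rho^k/R)^{qj}$, with $C$ independent of $R$.
\end{lemma}

\begin{proof}
Let $\Lambda(\y_1,\dots,\y_q)=\sum_U8^{-q|U|}\y_1(U)\cdots\y_q(U)$. By H\"older's inequality, its modulus is at most $\prod_i\|\y_i\|$. Given $\omega_1,\dots,\omega_q\in\cP_j(z)$, let $L=J_1\cup\dots\cup J_q$ and let $\x^s$ be as in Lemma \ref{lem:insens}. Put $\y_i^s=\x^s$ for $i\le q/2$ and $\y_i^s=\overline{\x^{\bar s}}$ for $i>q/2$. These are polynomials in $s$. Define
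\[
\Theta(s)=\frac{\Lambda\big(8^{-|S_1|}D_{S_1}\y_1^s,\dots,8^{-|S_q|}D_{S_q}\y_q^s\big)}{\Lambda(\y_1^s,\dots,\y_q^s)} .
\]
At $s=1$ the denominator equals $\|\x\|^q$, so $|\Theta(1)|\le1$. Expanding $\|\x_{z,j}\|^q$, we obtain
\begin{equation}\label{eq:expand}
\E\bigg[\frac{\|\x_{z,j}\|^q}{\|\x\|^q}\bigg]\le(C\rho^k)^{qj}\sum_{\omega_1,\dots,\omega_q}n^{-v_1-\dots-v_q}\Big|\E\Big[\Theta(1)\prod_iY^{J_i}\Big]\Big| .
\end{equation}

Let $\mathcal G$ be the event that \eqref{eq:insens} holds for every choice of the values $(X_e)_{e\in L}$. It is determined by the edges outside $L$. Each choice has probability at least $n^{-kq^2}\ge\ee^{-kq^3}$, so $\P(\mathcal G^c)\le\ee^{-6kq^3}$. Since $|\prod_iY^{J_i}|\le\ee^{kq^3}$ and $R\le\kappa\le\ee^{kq}$, the event $\mathcal G^c$ contributes at most $\ee^{-5kq^3}\le R^{-qj}$ to the last expectation in \eqref{eq:expand}.

On $\mathcal G$, and for $|s|\le R$, the numerator of $\Theta(s)$ has modulus at most $\ee^{1/4}\|\x^0\|^q$. The denominator differs from $\|\x^0\|^q>0$ by at most $(\ee^{1/4}-1)\|\x^0\|^q$. Hence $\Theta$ is analytic and bounded by $2$ on this disc, and its Taylor coefficients satisfy $|\Theta_m|\le2R^{-m}$.

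Given the edges outside $L$, the function $\Theta$ is a rational function of $(sY_e)_{e\in L}$ that is regular at the origin. So $\Theta_m$ is a homogeneous polynomial of degree $m$ in $(Y_e)_{e\in L}$. Let $u$ be the number of edges that lie in exactly one $J_i$. If $m<u$, every monomial of $\Theta_m$ misses one of these edges, and thus $\Theta_m\prod_iY^{J_i}$ has conditional mean zero. The terms with $m\ge u$ add up to at most $4R^{-u}$. With \eqref{eq:mom} and \eqref{eq:single}, we conclude that
\[
\Big|\E\Big[\Theta(1)\prod_iY^{J_i}\Big]\Big|\le5R^{-u}\prod_i\frac{2^j}{P_{J_i'}}\le5\Big(\frac2R\Big)^{qj}\prod_i\frac{R^{2e_{J_i'}}}{P_{J_i'}} .
\]
Insert this in \eqref{eq:expand} and sum over $\omega_q,\dots,\omega_1$, using Lemma \ref{lem:count}(d) with $x=R^2$. Each sum is at most $C^j(1+R^2/\kappa)^{qj}\le(\ee C)^j$, by \eqref{eq:R}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:formula}}]
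For a fixed $t$, with probability at least $1-2n^{-7}$ we have
\begin{equation}\label{eq:goal}
\|\x_{z,j}\|\le2^{-j}\|\x\|\qquad\text{for all }z\in\Sigma,\ j\ge1 .
\end{equation}
Under the second condition in \eqref{eq:condrho}, this is Lemma \ref{lem:rooted}. Under the first, that lemma covers all $j>q$, because then $n\le\ee^j$. For $j\le q$, take $R=2\ee^{10}C\rho^k$ with $C$ from Lemma \ref{lem:average}. Then \eqref{eq:R} holds, and by Markov's inequality a given pair $(z,j)$ fails with probability at most $n^{-10j}$.

By \eqref{eq:KS} and \eqref{eq:goal}, $\|D_{\{z\}}\x\|\le2\|\x\|$ for every $z$. Every non-empty $U$ contains some $z$, so
\[
\|\x\|^q\le|\Xi(t)|^q+\sum_{z\in\Sigma}8^{-q}\|D_{\{z\}}\x\|^q\le|\Xi(t)|^q+2n4^{-q}\|\x\|^q .
\]
As $2n4^{-q}\le1/2$, we get $|\Xi(t)|\ge\|\x\|/2>0$, and hence $|\x(U)|\le2\cdot8^{|U|}|\Xi(t)|$ for all $U$.

Next we pass from one point to the whole disc. Directly from the definitions,
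\[
(1+y)^{v_H}\,\Xi\Big(\frac t{1+y}\Big)=\sum_{U\subseteq V(H)}y^{|U|}\x(U).
\]
For complex $y$ with $|y|\le1/(24n)$, the terms with $U\neq\emptyset$ add up to at most $2(\ee^{1/3}-1)|\Xi(t)|<|\Xi(t)|$ in modulus. So $\Xi$ has no zero in $\{t/(1+y):|y|\le1/(24n)\}$.

The coefficient of $t^v$ in $\Xi$ is always at most $n^v(1+n^k)^{\Delta v}$ in modulus, so there is no zero with $|t|\le t_0:=1/(3n(1+n^k)^\Delta)$. The annulus $t_0\le|t|\le\rho$ is covered by $O(n^2\log(\rho/t_0))=O(n^4)$ sets of the above form. A union bound proves the first assertion.

The rest is deterministic. Write $\Xi(t)=\prod_i(1-t/\zeta_i)$, with at most $n$ factors and $|\zeta_i|>\rho\ge100$. Then $|\psi_v|\le n\rho^{-v}$, the coefficient of $t^v$ in $\Xi$ is at most $\binom nv\rho^{-v}$ in modulus, and $\Xi\ge0.98^n$ on $[0,2]$. For $0\le v\le n$,
\[
\int_2^\infty t^v\nu(dt)=\frac{n^v}{n!}\int_0^{n/2}x^{n-v}\ee^{-x}dx
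\le\frac{n^v\ee^{n/2}}{n!}\int_0^\infty x^{n-v}\ee^{-2x}dx
=\frac{\pi_v\ee^{n/2}}{2^{n-v+1}}\le\frac{6^v}2\ee^{-0.19n}.
\]
It follows that $\int_2^\infty|\Xi|\,d\nu\le\frac12\ee^{-0.13n}$, while $\int_0^2\Xi\,d\nu\ge\frac12\ee^{-0.03n}$. By \eqref{eq:gamma}, $W$ equals $\int_0^2\Xi\,d\nu$ with relative error at most $\ee^{-n/10}$. In particular, $W>0$. Finally, $|\log\Xi(t)-\sum_{v\le\ell}\psi_vt^v|\le n(2/\rho)^\ell$ on $[0,2]$.
\end{proof}

\section{Asymptotic normality}

In this section $\kappa\to\infty$, and $\kappa$ exceeds a large power of $2\Delta$. By \eqref{eq:kk1}, this is so under the assumptions of both Theorem \ref{thm:clt} and Theorem \ref{thm:normal}. We may therefore assume that every $C$ below is at most $\kappa^{1/24}$.

The fluctuations come from the connected part of the Hoeffding decomposition,
\[
f=\sum_{v\ge1}f_v,\qquad f_v=\sum_{J\text{ connected}:\,v_J=v}a_JY^J,\qquad s_v^2=\Var[f_v].
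\]

\begin{proposition}\label{prop:f}
We have $\Var[f]\sim\sigma^2$ and $f/\sigma\overset d\to\mathcal N$.
\end{proposition}

\begin{proof}
By \eqref{eq:JF}, $\sigma^2=\sum_v\pi_vs_v^2$. Here $\pi_v\to1$ uniformly for $v\le n^{1/3}$, and the other terms contribute $o(n^{-k})=o(\sigma^2)$ by \eqref{eq:tail}. This proves the first claim.

Fix $m\ge3$. The $m$-th cumulant of $f$ is the sum, over polymers $\omega_1,\dots,\omega_m$, of $n^{-v_1-\dots-v_m}$ times the joint cumulant of $Y^{J_1},\dots,Y^{J_m}$. The joint cumulant is at most $O_m(1)$ times the right-hand side of \eqref{eq:mom} in modulus. It vanishes unless the sequence is a double cover whose images cannot be split into two edge-disjoint groups. At the cost of a factor $m!$, we may thus assume that $\omega_1$ has the fewest edges and that $J_i'\neq\emptyset$ for $i\ge2$.

Write $j_i=e_{J_i}$, $j_i'=e_{J_i'}$ and $j=\sum_ij_i$. Since $j_2'\le j_1\le j/3$, inequality \eqref{eq:single} with $u=0$ gives
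\begin{equation}\label{eq:sixth}
\sum_{i\ge3}j_i'\ge j/6 .
\end{equation}
For given $j$ there are at most $4^j$ choices of the numbers $j_i,j_i'$. Fix them, and sum over $\omega_m,\dots,\omega_3$. There are at most $2^j$ choices of $J_i'$, so by Lemma \ref{lem:count}(a),(c) the sum over $\omega_i$ is at most $2^jC^{j_i}\sigma\kappa^{-j_i'/2}$. Lemma \ref{lem:count}(e) bounds the remaining sum over $\omega_1,\omega_2$. The modulus of the cumulant is therefore at most
\[
O_m(1)\,\sigma^m\sum_{j\ge1}\big(2^mC\kappa^{-1/12}\big)^j=o(\sigma^m),
\]
and the method of moments applies.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:normal}}]
Necessity was shown in Section 3, so let $\sigma\to0$. By \eqref{eq:hoeff} and \eqref{eq:JF},
\[
\E[(W-1-f)^2]=\sum_{F\text{ connected}}\frac{(\pi_{v_F}-1)^2}{\pi_{v_F}}\theta_F+\sum_{\substack{F\text{ with at least}\\ \text{two components}}}\pi_{v_F}\theta_F .
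\]
The terms with $v_F\le n^{1/3}$ contribute $o(\sigma^2)+O(\ee^{\sigma^2}-1-\sigma^2)=o(\sigma^2)$. By H\"older's inequality and \eqref{eq:tail}, the other terms contribute at most
\[
\ee^{-n^{1/3}}\exp\Big(\sum_{F\text{ connected}}\ee^{2v_F}\theta_F\Big)\le\exp\big(-n^{1/3}+\sigma^{3/2}n^{1/4}\big)=o(\sigma^2).
\]
Proposition \ref{prop:f} now yields $\Var[W]\sim\sigma^2$ and $(W-1)/\sigma\overset d\to\mathcal N$.
\end{proof}

For larger $\sigma$ we need the coefficients $\psi_v$. Given polymers $\omega_1,\dots,\omega_m$, consider the graph on $[m]$ in which distinct $i,i'$ are adjacent when $S_i\cap S_{i'}\ne\emptyset$. Let $\tau(\omega_1,\dots,\omega_m)$ be its number of spanning trees, and let $\varphi(\omega_1,\dots,\omega_m)$ be the sum of $(-1)^{e_G}$ over its connected spanning subgraphs $G$. The Mayer expansion and Penrose's inequality (see \cite{Pen,SS}) state that
\begin{equation}\label{eq:mayer}
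\log\Xi(t)=\sum_{m\ge1}\frac1{m!}\sum_{\omega_1,\dots,\omega_m}\varphi(\omega_1,\dots,\omega_m)\prod_iw(\omega_i),\qquad|\varphi|\le\tau ,
\end{equation}
where the identity is one of formal power series in $t$. Let $\psi_{v,m,j}$ be the part of $\psi_v$ that comes from $m$ polymers with $j$ edges in total. It vanishes unless $m\le j\le\Delta v$ and $v\le kj$.

\begin{lemma}\label{lem:cluster}
Let $2j\le\kappa$. Then
\[
\big|\E[\psi_{v,m,j}]\big|\le\sigma^2C^j(j/\kappa)^{j/6}\quad(m\ge3),\qquad
\Var[\psi_{v,m,j}]\le\sigma^2C^j(j/\kappa)^{j/3}\quad(m\ge2).
\]
\end{lemma}

\begin{proof}
We first show that, for $3\le m\le j\le\kappa$,
\begin{equation}\label{eq:S}
\mathcal S_{m,j}:=\frac1{m!}\sum\tau(\omega_1,\dots,\omega_m)\prod_i\frac{n^{-v_i}}{P_{J_i'}}\le\sigma^2C^j(j/\kappa)^{j/6},
\end{equation}
where the sum is over double covers with $j$ edges in total. The summand is symmetric. At the cost of a factor $m^2$, we may assume that $\omega_1$ has the fewest edges and that $J_2$ shares an edge with $J_1$.

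Fix the sizes $j_i$ and a spanning tree rooted at $1$, and let $b(i)$ be the parent of $i$. List the polymers so that $\omega_1,\omega_2$ come first and every other one comes after its parent. Define $J_i'$ with respect to this order and fix the sizes $j_i'$. They satisfy \eqref{eq:sixth}.

Now sum over the polymers with $i\ge3$, in reverse order. If $j_i'=0$, we use only that $S_i$ contains one of the at most $2kj_{b(i)}$ points of $S_{b(i)}$. By Lemma \ref{lem:count}(a), the sum over $\omega_i$ is then at most $j_{b(i)}C^{j_i}$. If $j_i'>0$, there are at most $j^{j_i'}$ choices of $J_i'$, and Lemma \ref{lem:count}(a),(b) give at most $C^{j_i}(j/\kappa)^{j_i'}$. The sum over $\omega_1,\omega_2$ is bounded by Lemma \ref{lem:count}(e). Altogether we get at most $\sigma^2C^j(j/\kappa)^{j/6}\prod_{i\ne1}j_{b(i)}$. The last product, summed over all trees, is at most $j^{m-1}\le m!\,\ee^j$. The choices of the sizes cost $4^j$, and \eqref{eq:S} follows.

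Only double covers contribute to the mean. So $|\E[\psi_{v,m,j}]|\le2^j\mathcal S_{m,j}$, by \eqref{eq:mom} and \eqref{eq:mayer}.

The variance is a sum of covariances over pairs of sequences of length $m$. A covariance vanishes unless the concatenated sequence is a double cover and its two halves share an edge. In that case, spanning trees of the halves can be joined by one fixed edge, so the product of the two values of $\tau$ is at most the value of $\tau$ on the concatenation. Hence $\Var[\psi_{v,m,j}]\le2\cdot4^j\binom{2m}m\mathcal S_{2m,2j}$, and \eqref{eq:S} completes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:clt}}]
It suffices to prove the convergence with some deterministic centring of the stated form, since such a centring then differs from the median by $o(\sigma)$. Passing to subsequences, we may assume that $\sigma\to0$ or $\inf_n\sigma>0$. In the first case $(W-1)/\sigma\overset d\to\mathcal N$ by the proof of Theorem \ref{thm:normal}, and hence $(\log W)/\sigma\overset d\to\mathcal N$.

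Let $\inf_n\sigma>0$. Put $\ell=\lceil\log n\rceil$ and $\Psi(t)=\sum_{v\le\ell}\psi_vt^v$. Theorem \ref{thm:formula} with $\rho=100$ gives
\begin{equation}\label{eq:logW}
\log W=\log\int_0^2\ee^{\Psi(t)}\nu(dt)+o_P(1).
\end{equation}

\emph{Step 1: the structure of $\Psi$.} Write $\Psi=g+h+\eta$, where $g(t)=\E[\Psi(t)]$ and $h(t)=\sum_{v\le\ell}f_vt^v$ collects the terms of \eqref{eq:mayer} with $m=1$. We have
\[
\sum_{1\le j\le\Delta\ell}C^j(j/\kappa)^{j/6}\to0 .
\]
Indeed, the $j$-th term is at most $2^{-j}$ by \eqref{eq:cond} and \eqref{eq:kk1}, and it tends to zero for each fixed $j$. A term with $m=2$ has non-zero mean only if $J_1=J_2$, and then $\varphi=-1$. So Lemma \ref{lem:cluster} implies
\begin{equation}\label{eq:geta}
\E\Big[\sup_{|t|\le3}|\eta(t)|\Big]=o(\sigma),\qquad
\sup_{|t|\le3}\Big|g(t)+\frac12\sum_{2v\le\ell}s_v^2t^{2v}\Big|=o(\sigma^2).
\end{equation}
By \eqref{eq:tail}, each of $\sigma^2$, $\sum_v9^vs_v^2$ and $(\sum_v3^vs_v)^2$ is at most $Cn/\kappa$. With Cauchy's estimate, this gives
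\begin{equation}\label{eq:lip}
\E\Big[\sup_{0\le t\le2}|\Psi'(t)|\Big]\le\E\Big[\sup_{|t|\le3}|\Psi(t)|\Big]=O(1+Cn/\kappa).
\end{equation}

\emph{Step 2: localization of the integral.} Let $v_0=\lceil4k\log n/\log\kappa\rceil$. Then $2v_0\le\ell$ for large $n$, and \eqref{eq:tail} gives $s_v^2\le\kappa^{-v/(4k)}$ for $v>v_0$. Thus
\begin{equation}\label{eq:v0}
\sum_{v>v_0}v^24^vs_v^2\to0 .
\end{equation}
Since $\kappa\ge C\log n$ and $\kappa\to\infty$, we have $v_0(C/\kappa+n^{-1/2})\to0$. We can therefore choose $\delta=\delta_n$ with
\[
C/\kappa+n^{-1/2}=o(\delta),\qquad v_0\delta\to0 .
\]
By \eqref{eq:lip}, $\sup_{[0,2]}|\Psi'|=o_P(n\delta)$. The density of $\nu$ is proportional to $t^{-n-2}\ee^{-n/t}$. Its logarithmic derivative is at least $n\delta/8$ on $(0,1-\delta/2]$, and at most $-n\delta/8$ on $[1+\delta/2,2]$. So, with probability tending to one, the density of $\ee^{\Psi}\nu$ decays at exponential rate at least $n\delta/10$ as $t$ moves away from $1$ in these intervals. Shifting by $\delta/2$ towards $1$, we see that the set $|t-1|>\delta$ carries a fraction at most $2\ee^{-n\delta^2/20}=o(1)$ of the integral in \eqref{eq:logW}. We may thus integrate over $[1-\delta,1+\delta]$ only.

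\emph{Step 3: conclusion.} For $|t-1|\le\delta$, orthogonality and \eqref{eq:v0} give
\[
\E[h'(t)^2]=\sum_{v\le\ell}v^2t^{2v-2}s_v^2=O(v_0^2\sigma^2).
\]
Integrating over $t$, we get $\E[\sup_{|t-1|\le\delta}|h(t)-h(1)|]=O(\delta v_0\sigma)=o(\sigma)$. Also $h(1)=f+o_P(1)$ by \eqref{eq:v0}. Together with \eqref{eq:geta}, this shows that
\[
\log W=b_n+f+o_P(\sigma),\qquad b_n=\log\int_{1-\delta}^{1+\delta}\ee^{g(t)}\nu(dt).
\]
By \eqref{eq:geta}, \eqref{eq:v0} and $\Var[f]\sim\sigma^2$, we have $g(t)=-(\frac12+o(1))\sigma^2$ uniformly on $[1-\delta,1+\delta]$. The $\nu$-measure of this interval tends to one. Hence the deterministic number $b_n$ equals $-(\frac12+o(1))\sigma^2$, and Proposition \ref{prop:f} finishes the proof.
\end{proof}

\section{Appendix}

The inequality below concerns polynomials in $Y$ with random coefficients. The coefficient of one monomial may depend on the variables of the others, and no bound on its size is assumed. Connectedness is what makes up for this dependence.

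\begin{proposition}\label{prop:self}
Let $\|\cdot\|$ be a weighted $\ell^q$-norm, $q\ge2$, on a finite-dimensional complex space, and let $r\ge\max\{q,\log n\}$. Let $T\subseteq[n]$, and let $\mathcal J$ be a family of hypergraphs $J\subseteq K_n^*$ with $j\ge1$ edges, all of whose components meet $T$. For $J\in\mathcal J$, let $c_J$ be a random vector determined by the edges disjoint from $T\cup V(J)$. Then, with probability at least $1-\ee^{-10rj}$,
\[
\Big\|\sum_{J\in\mathcal J}c_JY^J\Big\|^2\le(4\ee^{k+10}r)^j\sum_{J\in\mathcal J}\frac{\hY^J}{P_J}\|c_J\|^2 .
\]
\end{proposition}

\begin{proof}
Put $V_e=Y_e^2+\E[Y_e^2]$, so that $0<V_e\le2\hY_e/p_{|e|}$. We use the convention $0/0=0$.

\emph{Step 1: deterministic coefficients.} Let $g_B$ be fixed vectors indexed by edge sets $B$, and let
\[
g=\sum_Bg_BY^B,\qquad N^2=\sum_B(2r)^{e_B}V^B\|g_B\|^2 .
\]
We claim that
\begin{equation}\label{eq:onestep}
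\E\big[(\|g\|/N)^{2r}\big]\le1 .
\end{equation}
For independent uniform signs $\varepsilon_e$ and scalars $\alpha_B$, Bonami's inequality \cite{Bon} gives
\[
\Big(\E\Big|\sum_B\alpha_B\varepsilon^B\Big|^{2r}\Big)^{1/r}\le\sum_B(2r)^{e_B}|\alpha_B|^2 .
\]
The complex case follows from the real one by separating real and imaginary parts. Since $2\le q\le2r$, two applications of Minkowski's inequality extend the bound to vectors $\alpha_B$, with $\|\cdot\|$ in place of the modulus.

Let $Y'$ be an independent copy of $Y$, and set
\[
\tilde g=\sum_Bg_B(Y-Y')^B,\qquad\tilde N^2=\sum_B(2r)^{e_B}\big((Y-Y')^B\big)^2\|g_B\|^2 .
\]
The variables $Y_e-Y_e'$ are independent and symmetric. Conditioning on their moduli, we get $\E[(\|\tilde g\|/\tilde N)^{2r}]\le1$. If $\E'$ denotes the expectation over $Y'$, then $g=\E'[\tilde g]$ and $N^2=\E'[\tilde N^2]$. By the Cauchy--Schwarz inequality, $\|g\|^2\le N^2\,\E'[\|\tilde g\|^2/\tilde N^2]$. Jensen's inequality now yields \eqref{eq:onestep}.

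\emph{Step 2: induction.} Suppose that $T$, all $J\in\mathcal J$, and all edges on which the $c_J$ depend lie inside a set $\Omega\subseteq[n]$. We show by induction on $j\ge0$ that there are variables $\xi_J\ge0$, determined by the edges inside $\Omega$, such that
\begin{equation}\label{eq:induct}
\Big\|\sum_Jc_JY^J\Big\|^2\le(2r)^j\sum_J\xi_JV^J\|c_J\|^2,\qquad\E[\xi_J^r]\le1 .
\end{equation}
For $j=0$ take $\xi_\emptyset=1$. For $j\ge1$, let $B(J)$ be the non-empty set of edges of $J$ that meet $T$. Then
\[
g:=\sum_Jc_JY^J=\sum_Bg_BY^B,\qquad g_B=\sum_{J:\,B(J)=B}c_JY^{J\setminus B}.
\]
All the $g_B$ are determined by the edges inside $\Omega\setminus T$, while the $Y^B$ involve only edges that meet $T$. By \eqref{eq:onestep}, conditionally on the edges inside $\Omega\setminus T$, the variable $\xi=\|g\|^2/N^2$ has $r$-th moment at most $1$.

If $B(J)=B$, every component of $J\setminus B$ meets $V(B)\setminus T$. So the induction hypothesis applies to $g_B$, with $\Omega\setminus T$ and $V(B)\setminus T$ in place of $\Omega$ and $T$. It provides variables $\xi_J'$ determined by the edges inside $\Omega\setminus T$. Inserting the resulting bounds on $\|g_B\|^2$ into $\|g\|^2=\xi N^2$, we obtain \eqref{eq:induct} with $\xi_J=\xi\xi_J'$.

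\emph{Step 3: union bound.} Take $\Omega=[n]$. Since $|\mathcal J|\le n^{kj}\le\ee^{krj}$, Markov's inequality shows that $\max_J\xi_J\le\ee^{(k+10)j}$ with probability at least $1-\ee^{-10rj}$. Together with $V^J\le2^j\hY^J/P_J$, this proves the proposition.
\end{proof}

\end{document}
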